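\documentclass[11pt,letterpaper]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\SBM}{\mathrm{SBM}}
\newcommand{\dkl}{d_{\mathrm{KL}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\tr}{tr}

\title{Learning Communities on Arbitrary Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

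\begin{abstract}
We study exact recovery of two communities from noisy pairwise observations. An arbitrary host
graph specifies which pairs of vertices are observed, and each observation is a random bit whose
bias depends on whether the two vertices belong to the same community. The model includes decoding
vertex labels from noisy edge parities, as well as block models with spatial constraints. Efficient
algorithms that reach the information-theoretic threshold were known for special host graphs, such
as random graphs, rings, grids, and geometric graphs.

In this paper, we show that the threshold can be reached in polynomial time on \emph{every} host
graph. For constant observation probabilities, if any estimator recovers the communities with high
probability, then our algorithm does so at any slightly lower level of noise. We make no
assumptions on degrees, expansion, or geometry. The proof uses the robustness of semidefinite
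programming to outlier edges, although the model has no adversary: we treat a small part of the
random noise as outliers.
\end{abstract}

\section{Introduction}

In many clustering problems, we can compare only some pairs of objects. A sequencing read links
nearby sites of a genome, a pixel is compared with the pixels around it, and two people interact
only if they meet. The available pairs form a \emph{host graph}, which is determined by the
application and need not resemble a random graph.

The optimal estimator in this setting is the maximum likelihood estimator. Computing it amounts to
solving an instance of Max Cut. Efficient algorithms with the same recovery threshold have been
found for one family of host graphs at a time. Spectral and semidefinite programming (SDP)
algorithms work on random graphs \citep{ABBS,HWX,Ban}, while algorithms that grow a solution from a
small seed work on rings, grids, and geometric graphs \citep{CKST,GNW}. For general host graphs,
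\citet{ABBS} and \citet{CSG} gave conditions under which maximum likelihood succeeds, but no
efficient algorithm was known to match it. Their work leaves open the following question:
\textit{Is there a host graph on which the communities can be recovered exactly, but not in
polynomial time?}

We show that, up to an arbitrarily small change in the level of noise, the answer is no.

\begin{definition}[Block model on a host graph]\label{def:model}
Let $G=(V,E)$ be a graph on $n$ vertices, possibly with parallel edges, and let $0<b<a<1$. An
instance of $\SBM(G,a,b)$ is generated as follows.
\begin{enumerate}
\item A labeling $x\in\{\pm1\}^V$ is chosen uniformly at random. For $e=(u,v)$, we write $x_e=x_ux_v$.
\item For every $e\in E$, we independently draw a bit $y_e$. It equals $1$ with probability $a$ if
$x_e=1$, and with probability $b$ if $x_e=-1$.
\end{enumerate}
An estimator is given $G$ and $y$. It \emph{succeeds} if it outputs $x$ or $-x$. We denote by
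$\opt(G,a,b)$ the smallest failure probability of any estimator, efficient or not.
\end{definition}

When $a=1-\varepsilon$ and $b=\varepsilon$, we observe the parity of every edge and each parity is
flipped with probability $\varepsilon$. This case is known as the censored block model, or as
synchronization over $\mathbb{Z}_2$.

\begin{theorem}[Exact Recovery]\label{thm:main}
Fix $0<b<b'<a'<a<1$. There are a constant $C$ and a randomized polynomial-time algorithm such
that, for every host graph $G$ on $n\ge2$ vertices, the algorithm fails on $\SBM(G,a,b)$ with
probability at most
$$C\cdot\opt(G,a',b')+\frac{C}{\ln n}.$$
\end{theorem}

\begin{corollary}
For any sequence of host graphs of growing size, consider the set of pairs $(a,b)$ for which some
estimator succeeds with probability $1-o(1)$, and the set of pairs for which some polynomial-time
algorithm does. These two sets have the same interior.
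\end{corollary}

Indeed, for every interior point $(a,b)$ of the first set, that set also contains a point $(a',b')$
with $b<b'<a'<a$. We derive Theorem~\ref{thm:main} from a result in which most of the input is
worst-case. Denote by $\partial S$ the set of edges with exactly one endpoint in $S$.

\begin{definition}\label{def:stable}
Let $c,\delta,\theta\in(0,1)$.
\begin{enumerate}
\item A graph is \emph{$c$-thick} if every partition of its vertices into $j$ nonempty parts cuts
at least $cj\ln j$ edges, for every $j$.
\item Weights $w\in[-1,1]^E$ are \emph{$\delta$-stable} for a labeling $x$ if
$\sum_{e\in\partial S}w_ex_e\ge\delta|\partial S|$ for every $S\subseteq V$.
\item A \emph{$\theta$-hint} for $x$ is a vector $(x_e\xi_e)_{e\in E}$, where the
$\xi_e\in\{\pm1\}$ are independent and $\E\xi_e=\theta$.
\end{enumerate}
\end{definition}

\begin{theorem}[Stable Instances with Hints]\label{thm:stable}
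Fix $c,\delta,\theta\in(0,1)$. There is a randomized polynomial-time algorithm with the following
guarantee. Let $G$ be any $c$-thick graph, $x$ any labeling, and $w$ any weights that are
$\delta$-stable for $x$. Given $G$, $w$, and two independent $\theta$-hints, the algorithm outputs
$x$ or $-x$ with probability $1-O(1/\ln n)$.
\end{theorem}

The constant $\theta$ may be arbitrarily small. In particular, the hints alone may be far too noisy
to determine $x$. We now compare Theorem~\ref{thm:main} with what was known.
\begin{itemize}
\item The guarantees for the SDP on deterministic host graphs \citep{ABBS,BH} require a spectral
gap or a large Cheeger constant. We require neither, and we lose no constant factor in the threshold.
\item The sharp results of \citet{CKST} and \citet{GNW} rely on the geometry of particular graphs
and on an explicit formula for the threshold. Our algorithm is the same for all graphs, and the
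proof never computes the threshold.
\item Every sufficient condition for maximum likelihood, such as those of \citet{CSG}, becomes a
sufficient condition for an efficient algorithm, provided that it holds with a little slack.
\end{itemize}
Our result is for two communities and constant $a$ and $b$, and it does not allow an adversary to
modify the observations. The degree of the polynomial in the running time depends on $a,b,a',b'$
and is very large. We have not tried to reduce it.

\paragraph{Related Work}
Our starting point is the work of \citet{MMV16} on the Stochastic Block Model with modeling errors.
They showed that the SDP solution remains geometrically close to the planted partition when some
edges are corrupted arbitrarily, and they transferred their guarantees between distributions using
the KL divergence. They consider partial recovery on the complete host graph. To our knowledge,
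Theorem~\ref{thm:main} is the first result that reaches the threshold for exact recovery
efficiently on all host graphs. We discuss other work in Section~\ref{sec:prior}.

\subsection{Techniques}

We first split the observations into three parts that are independent given $x$: a slightly
noisier copy of $y$, and two hints. If exact recovery is possible with some slack, then the host
graph is thick and the log-likelihood weights of the first part are stable. This reduces
Theorem~\ref{thm:main} to Theorem~\ref{thm:stable}.

The algorithm for Theorem~\ref{thm:stable} repeatedly chooses two vertices, determines their
relative sign, and merges them. It never looks at the hints when it \emph{chooses} the vertices.
Hence the same two hints can be used in all steps. When $N$ vertices remain, a step must fail with
probability much less than $1/N$. We achieve this in three stages.

First, we use the SDP to predict most edge parities with a small probability of error. Here we
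follow the main idea of \citet{MMV16}. The planted solution beats every distant SDP solution by a
margin, and an outlier edge changes this margin by at most a constant, so a few outliers cannot
move the optimum far. They control the random noise with the Grothendieck inequality, as did
\citet{GV}. That gives an error polynomially small in the degree, which is not enough for us. We
instead apply their argument to the noise itself. We show that, after a tiny set of edges is
repaired, the noise obeys a strong spectral bound, and we regard the repaired edges as outliers.

Second, we boost the predictor. A change of measure in the KL divergence shows that rerunning it
with extra noise produces a correct prediction, except on a very rare set of hints. The second hint
then selects a good run. On any fixed set of polylogarithmically many reliable edges, the result
has only $O(\log N)$ errors, with probability $1-O(N^{-2})$.

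Third, we remove these last errors using stability. We find a set of vertices $U$ that has few
outgoing edges and has no small cut with two large sides. If $U$ is small, then only a constant
number of its labelings are consistent with stability, and all of them agree on some edge. If $U$
is large, then $O(\log N)$ wrong edges can cut off only a constant number of vertices, and
stability exposes such a set.

Several tools come from elsewhere. The repair argument uses the barrier method of \citet{BSS} with
the potential and random updates of \citet{LS}. The removal of edges of high effective resistance
is related to the work of \citet{AALO} and uses the determinant potential of \citet{CMP}. Our
boosting lemma is a form of reverse hypercontractivity \citep{MOS}, which we prove with a coupling
in the style of \citet{Mar}. The choice of $U$ combines the recursion of \citet{KT} and
\citet{CCHPP} with a concave potential as in \citet{KS}. We count small cuts using tree packings,
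following \citet{Kar}.

\paragraph{Organization}
We set up notation and the SDP in Section~\ref{sec:prelim}. We analyze the SDP solution in
Section~\ref{sec:sdp} and boost it in Section~\ref{sec:kl}. In Section~\ref{sec:set}, we find the
set $U$. Sections~\ref{sec:first} and~\ref{sec:second} give the algorithms for small and large $U$.
We prove Theorems~\ref{thm:stable} and~\ref{thm:main} in Section~\ref{sec:recovery}. The repair
lemma is proved in Appendix~\ref{app:conc}, and the necessary conditions for recovery in
Appendix~\ref{app:lb}.

\section{Overview of Prior Work}\label{sec:prior}

\paragraph{Random and Geometric Host Graphs}
\citet{ABBS} found the threshold for the censored block model on Erd\H{o}s--R\'enyi host graphs,
in the regime of high noise, and showed that an SDP comes within a factor of two. \citet{HWX} and
\citet{Ban} proved that the SDP is optimal on these graphs. \citet{CKST} gave nearly linear-time
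algorithms with optimal sample complexity for lines, rings, grids, and small-world graphs.
\citet{ABS} studied a block model on random geometric graphs, and \citet{GNW} gave an efficient
algorithm that reaches its threshold for exact recovery.

\paragraph{General Host Graphs}
For deterministic regular graphs, \citet{ABBS} bounded the performance of maximum likelihood in
terms of the Cheeger constant, and that of the SDP in terms of the spectrum. \citet{CSG} related
the information-theoretic threshold to the minimum cut and the number of small cuts.
\citet{GRSY}, \citet{FSR}, and \citet{BH} considered a variant with noisy vertex labels. Their
efficient algorithms use planarity, tree decompositions, and expansion, respectively. For arbitrary
graphs, \citet{MMV15} and \citet{GHKM} gave algorithms whose guarantees allow errors on
$n\operatorname{polylog}n$ edges. In our setting, the whole graph may have only $O(n\log n)$ edges.

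\paragraph{Stable Instances and Modeling Errors}
\citet{BL} introduced stable instances of Max Cut. \citet{MMV14} solve instances whose optimum
survives a rescaling of the edge weights by factors up to order $\sqrt{\log n}\log\log n$.
Definition~\ref{def:stable} allows an arbitrarily small constant margin, and the hints make up for
the difference. Splitting the observations in order to boost a rough solution is a standard
technique; see \citet{CRV} and \citet{MMV16}. Recently, \citet{HHMRS} obtained nearly optimal
accuracy in the sparse Stochastic Block Model with corrupted edges. Their result concerns partial
recovery on the complete host graph.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Sections~\ref{sec:sdp}--\ref{sec:second} describe one step of the algorithm. In these sections,
$H=(V,E)$ is a $c$-thick graph with $N$ vertices and $M\le N^3$ edges, the weights $w$ are
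$\delta$-stable for $x$, and we have two independent $\theta$-hints. We let $\ell=\ln N$. By
thickness, $M\ge cN\ell$. A labeling $z$ is \emph{wrong} on an edge $e$ if $z_e\ne x_e$.

We use the following constants, which depend only on $c$, $\delta$, and $\theta$:
\begin{gather*}
p_0=\frac{1-\theta}{8},\qquad \kappa=\lceil4p_0^{-3}\rceil+2,\qquad
K=\Bigl\lceil\frac{8(\kappa+2)}{c\theta^2}\Bigr\rceil,\\
D=\Bigl\lceil\frac{6K}{\delta}\Bigr\rceil,\qquad J=\Bigl\lceil\frac{240KD}{\delta}\Bigr\rceil+1,
\qquad q=3K+2^{J+2}D.
\end{gather*}
We assume that $N\ge N_0$ for a sufficiently large constant $N_0=N_0(c,\delta,\theta)$. Asymptotic
notation in these sections is for $N\to\infty$ and may hide dependence on $c$, $\delta$, $\theta$.
We also let
$$\lambda=2\lfloor c\ell/4\rfloor\in[c\ell/4,\,c\ell/2],\qquad \eta=\ell^{-1/4},\qquad
\rho=\exp(-\ell^{1/5}).$$
The volume $\vol(S)$ is the sum of the degrees in $H$ of the vertices in $S$. We say that $S$ is
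\emph{large} if $\vol(S)>q\lambda$. We ignore the rounding of real parameters.

\subsection{SDP Relaxation}

For an edge $e=(u,v)$, let $\chi_e\in\mathbb{R}^V$ have entries $1$ at $u$, $-1$ at $v$, and $0$
elsewhere. Given a set of edges $E'$ and a hint $h$, we solve the following standard relaxation up
to additive error $1$:
\begin{equation}\label{eq:sdp}
\min\sum_{e=(u,v)\in E'}\|\bar u-h_e\bar v\|^2\qquad\text{s.t.}\quad\|\bar u\|^2=1\quad\forall u\in V.
\end{equation}
The planted solution assigns to $u$ the vector $x_u\bar e$, where $\bar e$ is a fixed unit vector.

\section{Structure of the Optimal SDP Solution}\label{sec:sdp}

In this section, we show that the SDP predicts almost every edge with a small probability of error.

\begin{theorem}\label{thm:decoder}
There is a randomized polynomial-time \emph{decoder} that maps $H$ and a $(\theta/2)$-hint to a
labeling. There is also a randomized polynomial-time procedure that, given only $H$, outputs a set
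$R\subseteq E$. With probability at least $1-N^{-2}$, the set $R$ has the following properties.
\begin{enumerate}
\item $|E\setminus R|\le M\ell^{-1/3}$.
\item For every $x$ and every $e\in R$, the decoder is wrong on $e$ with probability at most $\rho$.
\end{enumerate}
\end{theorem}

We call the edges in $R$ \emph{reliable}. The proof uses the following lemma, which we prove in
Appendix~\ref{app:conc}.

\begin{lemma}[Repair Lemma]\label{lem:repair}
Let $\beta\in(0,1)$ and $r>0$, and suppose that $p=\lfloor\beta^2/(160r)\rfloor\ge1$. Let
$v_1,\dots,v_m\in\mathbb{R}^N$ satisfy $0<\|v_j\|^2\le r$, and let $\xi_j\in\{\pm1\}$ be independent
with mean $\beta$. There is a random set $F\subseteq\{1,\dots,m\}$ with
$\E|F|\le(41/\beta)\,2^{-p}N$ such that
$$\sum_j\xi_j^Fv_jv_j^\top\succeq\frac\beta2\sum_jv_jv_j^\top-\frac\beta4I,$$
where $\xi_j^F=1$ for $j\in F$ and $\xi_j^F=\xi_j$ for $j\notin F$.
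\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:decoder}]
Let $\beta=\theta/2$, $r=\ell^{-1/4}$, and $\mu=(M/N)e^{-1/r}$. We first discard the edges of high
resistance. Start with $E'=E$, and let $L=\sum_{e\in E'}\chi_e\chi_e^\top$ denote the current
Laplacian. While some $e\in E'$ has $\chi_e^\top(L+\mu I)^{-1}\chi_e>r$, remove it from $E'$. By the
matrix determinant lemma, each removal multiplies $\det(I+L/\mu)$ by less than $1-r\le e^{-r}$.
This determinant is always at least $1$. By the AM--GM inequality, it is initially at most
$(1+2M/(N\mu))^N\le(3e^{1/r})^N$. Hence,
\begin{equation}\label{eq:discard}
|E\setminus E'|\le3N/r^2\le3M/(c\sqrt\ell).
\end{equation}

Now solve~\eqref{eq:sdp} for the final set $E'$ and the hint $h_e=x_e\xi_e$. For $e=(u,v)$, let
$d_e=\|x_u\bar u-x_v\bar v\|^2\in[0,4]$. The edge $e$ contributes $2-2\xi_e+\xi_ed_e$ to the value
of our solution and $2-2\xi_e$ to the value of the planted solution. Therefore,
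\begin{equation}\label{eq:optimal}
\sum_{e\in E'}\xi_ed_e\le1.
\end{equation}
Apply Lemma~\ref{lem:repair} to the vectors $(L+\mu I)^{-1/2}\chi_e$, $e\in E'$. Multiplying the
conclusion by $(L+\mu I)^{1/2}$ on both sides, we get
$$\sum_{e\in E'}\xi_e^F\chi_e\chi_e^\top\succeq\frac\beta2L-\frac\beta4(L+\mu I)=\frac\beta4(L-\mu I).$$
We evaluate this inequality on each coordinate of the unit vectors $x_u\bar u$ and sum over the
coordinates. This gives
$$\sum_{e\in E'}\xi_e^Fd_e\ge\frac\beta4\Bigl(\sum_{e\in E'}d_e-\mu N\Bigr).$$
We view the actual hint as the repaired hint with $|F|$ outliers. Each outlier changes the
left-hand side by at most $8$. So, by~\eqref{eq:optimal},
$$\E\sum_{e\in E'}d_e\le\mu N+\frac4\beta\bigl(1+8\,\E|F|\bigr)\le M\exp\bigl(-\Omega(\ell^{1/4})\bigr).$$

The decoder rounds the vectors with a random hyperplane, as in \citet{GW}. Given the vectors, it is
wrong on $e$ with probability $\psi_e/\pi\le\sqrt{d_e}/2$, where $\psi_e$ is the angle between
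$x_u\bar u$ and $x_v\bar v$. Let $\rho_e$ be the overall probability that it is wrong on $e$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{eq:avg}
\sum_{e\in E'}\rho_e\le M\exp\bigl(-\Omega(\ell^{1/4})\bigr).
\end{equation}
To make $\rho_e$ independent of $x$, the decoder draws a uniformly random labeling $\sigma$,
multiplies each $h_e$ by $\sigma_e$ before solving the SDP, and multiplies its output by $\sigma$.

We can now estimate $\rho_e$ by simulation. Run the decoder on $N$ independent hints that we
generate for the all-ones labeling. Let $R$ consist of the edges of $E'$ on which at most a
$\rho/2$ fraction of the runs are wrong. By Hoeffding's inequality, all empirical frequencies are
within $\rho/4$ of their means, except with probability $2M\exp(-N\rho^2/8)\le N^{-2}$. In this
case, item~2 holds, and every $e\in E'\setminus R$ has $\rho_e\ge\rho/4$. Item~1 then follows
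from~\eqref{eq:discard}, \eqref{eq:avg}, and Markov's inequality.
\end{proof}

From now on, we fix a set $R$ with the two properties in Theorem~\ref{thm:decoder}.

\section{KL-divergence and Boosting}\label{sec:kl}

In this section, we reduce the failure probability to $O(N^{-2})$, at the price of $K\lambda$ wrong
edges. It is important that $K$ does not depend on the number of edges that we ask about.

\begin{theorem}\label{thm:boost}
Let $B\subseteq R$ be a set of at most $1/(2\rho)$ edges, chosen independently of the hints. There
is a polynomial-time algorithm that, given $B$ and the two hints, outputs a labeling of $V$. With
probability at least $1-3N^{-2}$, this labeling is wrong on fewer than $K\lambda$ edges of $B$.
\end{theorem}

Let $\xi$ be the noise in the first hint. Obtain $\xi'$ from $\xi$ by flipping each coordinate
independently with probability $1/4$. Then $(x_e\xi'_e)$ is a $(\theta/2)$-hint, and we can generate
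it from the first hint. Denote the law of $(\xi,\xi')$ by $\cP$. The next lemma shows that we can
force $\xi$ into a set $\cA$, without changing the law of $\xi'$, at a small cost in the KL
divergence.

\begin{lemma}\label{lem:coupling}
Let $\cA\subseteq\{\pm1\}^E$ and $\alpha=\cP(\xi\in\cA)>0$. There is a distribution $\cQ$ on pairs
$(\xi,\xi')$ such that $\cQ(\xi\in\cA)=1$, the vector $\xi'$ has the same law under $\cQ$ as under
$\cP$, and
$$\dkl(\cQ,\cP)\le p_0^{-3}\ln(1/\alpha).$$
\end{lemma}
\begin{proof}
Let $P$ be the law of one pair $(\xi_j,\xi'_j)$ under $\cP$, and let $\pi$ and $\nu$ be its
marginals. All four values of $P$ are at least $p_0$. We generate the pairs one by one. Let $\pi_j$
be the law of $\xi_j$ under $\cP$, conditioned on $\xi\in\cA$ and on the values
$\xi_1,\dots,\xi_{j-1}$ generated so far. Let $\Delta=|\pi_j(1)-\pi(1)|$. We draw $(\xi_j,\xi'_j)$ from
$$Q_j(s,t)=\begin{cases}P(s,t)+(\pi_j(s)-\pi(s))\,\nu(t),&\text{if }\Delta\le p_0;\\
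\pi_j(s)\,\nu(t),&\text{otherwise.}\end{cases}$$
In both cases, $Q_j$ is a distribution with marginals $\pi_j$ and $\nu$. Thus $\xi$ has its original
law conditioned on $\cA$, and the $\xi'_j$ are independent with law $\nu$.

In the first case, we bound the KL divergence by the $\chi^2$-divergence and get
$\dkl(Q_j,P)\le2\Delta^2/p_0$. In the second case, $\dkl(Q_j,P)\le\ln(1/p_0)\le\Delta^2/p_0^3$. By
Pinsker's inequality, $\Delta^2\le\dkl(\pi_j,\pi)$. Using the chain rule twice, we obtain
$$\dkl(\cQ,\cP)=\sum_j\E\,\dkl(Q_j,P)\le p_0^{-3}\sum_j\E\,\dkl(\pi_j,\pi)=p_0^{-3}\ln(1/\alpha).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boost}]
A \emph{trial} generates a $(\theta/2)$-hint from the first hint as above and runs the decoder on
it. The trial is \emph{perfect} if its output is right on all edges of $B$. By the union bound, a
trial is perfect with probability at least $1/2$.

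Let $\cA$ be the set of vectors $\xi$ such that, given $\xi$, a trial is perfect with probability at
most $N^{1-\kappa}$. We claim that $\alpha=\cP(\xi\in\cA)<N^{-2}$. Suppose not. Take $\cQ$ from
Lemma~\ref{lem:coupling}, and add the independent random bits of the decoder to both $\cP$ and
$\cQ$. Let $\cE$ be the event that $\xi\in\cA$ and the trial is perfect. The decoder sees $\xi$ only
through $\xi'$, so $\cQ(\cE)\ge1/2$. By the data processing inequality,
$$2p_0^{-3}\ln N\ge\dkl(\cQ,\cP)\ge\cQ(\cE)\ln\frac1{\cP(\cE)}-\ln2.$$
Hence, $\cP(\cE)\ge\frac14N^{-4/p_0^3}>N^{1-\kappa}$. This contradicts the definition of $\cA$.

The algorithm runs $N^\kappa$ trials, which are independent given $\xi$. If $\xi\notin\cA$, then one
of them is perfect with probability at least $1-e^{-N}$. Among the resulting labelings, the
algorithm returns one that agrees with the second hint on the most edges of $B$. The second hint is
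independent of the trials. By Hoeffding's inequality, a labeling that is wrong on $s\ge K\lambda$
edges of $B$ scores at least as much as a perfect one with probability at most
$e^{-\theta^2s/2}\le N^{-\kappa-2}$. A union bound over the trials finishes the proof.
\end{proof}

\section{Structure of the Host Graph}\label{sec:set}

In this section, we find the set in which the algorithm looks for two vertices to merge. For
$U\subseteq V$, let $R(U)$ be the set of reliable edges with both endpoints in $U$, and let
$$\loss(U)=\vol(U)-2|R(U)|.$$
Note that at most $\loss(U)$ edges leave $U$. A \emph{seed} is a large set of at most $q+1$ vertices.

\begin{theorem}\label{thm:set}
Given $H$ and $R$, we can find in polynomial time sets $U\subseteq W\subseteq V$ with the following
properties.
\begin{enumerate}
\item The graph $H[W]$ has at least two vertices and is $\lambda$-edge-connected.
\item The set $U$ is large, and $\loss(U)\le2K\lambda+2\eta\vol(U)$.
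\item For every two disjoint seeds $X,Y\subseteq U$, we have a set $B(X,Y)\subseteq R$ of at most
$\ell^5$ edges that contains at least $K\lambda$ edges of every cut separating $X$ from $Y$.
\end{enumerate}
\end{theorem}

By item~1, all vertices of $W$ have degree at least $\lambda$. So every large subset of $W$ contains
a seed. Let $\phi=\ell^{-2}$. We say that a partition $(S,S')$ of $U$ is \emph{sparse} if the number
of reliable edges between $S$ and $S'$ is at most $K\lambda+\phi\min(\vol(S),\vol(S'))$.

\begin{lemma}\label{lem:flow}
Let $X,Y\subseteq U$ be disjoint and nonempty. In polynomial time, we can find either a set $B(X,Y)$
as in item~3, or a sparse partition $(S,S')$ of $U$ with $X\subseteq S$ and $Y\subseteq S'$.
\end{lemma}
\begin{proof}
Give every edge of $R(U)$ unit capacity. We build an integral flow from $X$ to $Y$ by augmenting
along shortest paths. Suppose that the current flow has value $j<K\lambda$. Let $S_t$ be the set of
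vertices reachable from $X$ by at most $t$ residual arcs. If $S_t$ misses $Y$ and
$(S_t,U\setminus S_t)$ is sparse, we return this partition.

Suppose that $S_t$ misses $Y$, the partition is not sparse, and $\vol(S_t)\le\vol(U)/2$. Then
$k>K\lambda+\phi\vol(S_t)$ edges of $R(U)$ leave $S_t$. The net flow through them is $j$, so at least
$(k-j)/2$ of them have residual capacity in the outward direction. Therefore,
$\vol(S_{t+1})\ge(1+\phi/2)\vol(S_t)$. Since $\vol(U)\le2N^3$, after $O(\ell/\phi)=O(\ell^3)$ steps
the set $S_t$ either meets $Y$ or has more than half of the volume of $U$.

We do the same backward from $Y$. Two sets with more than half of the volume intersect. So, unless
we find a sparse partition, there is an augmenting path of length $O(\ell^3)$. After $K\lambda$
augmentations, the flow uses $O(\ell^4)\le\ell^5$ edges. We let $B(X,Y)$ be the set of these edges.
Every cut separating $X$ from $Y$ carries $K\lambda$ units of flow, and thus contains at least
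$K\lambda$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:set}]
Start with the partition $\{V\}$. While the subgraph induced by some part has a cut with fewer than
$\lambda$ edges, split the part along this cut. Suppose that we end with $j$ parts. At most $j\lambda$
edges are cut. By thickness, $cj\ln j\le j\lambda\le cj\ell/2$, and so $j\le\sqrt N$.

The total loss of the parts is at most $2\sqrt N\lambda+2M\ell^{-1/3}\le\eta M$. The parts that are
not large have total volume at most $\sqrt Nq\lambda\le M$, so the large parts have total volume at
least $M$. Hence, some large part $W$ has $\loss(W)\le\eta\vol(W)$. It is not a single vertex, since
the loss of a single vertex equals its volume. This proves item~1.

For $1\le s\le2M$, define
$$f(s)=2K\lambda+\eta s\Bigl(2-\frac{\ln s}{\ln(2M)}\Bigr).$$
Then $\eta s\le f(s)\le2K\lambda+2\eta s$. Also, for $1\le s_1\le s_2$ with $s_1+s_2\le2M$,
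\begin{equation}\label{eq:concave}
f(s_1)+f(s_2)-f(s_1+s_2)\ge2K\lambda+\frac{\eta s_1\ln2}{\ln(2M)}\ge2(K\lambda+\phi s_1).
\end{equation}
We maintain a large set $U\subseteq W$ with $\loss(U)\le f(\vol(U))$, starting from $U=W$. Apply
Lemma~\ref{lem:flow} to all pairs of disjoint seeds in $U$; there are polynomially many. If we get
no sparse partition, then items~2 and~3 hold and we stop.

Otherwise, we get a sparse partition $(S,S')$. Both sides contain a seed, so both are large. The sum
$\loss(S)+\loss(S')$ equals $\loss(U)$ plus twice the number of reliable edges between $S$ and $S'$.
By~\eqref{eq:concave}, this sum is at most $f(\vol(S))+f(\vol(S'))$. Thus one of the sides satisfies
our invariant. We replace $U$ with this side and repeat. There are at most $N$ iterations.
\end{proof}

For $S\subseteq U$, let $\partial_US$ be the set of all edges of $H$ between $S$ and $U\setminus S$,
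and let $\out(S)$ be the number of edges between $S$ and $V\setminus U$. By stability and by item~1,
\begin{align}
\sum_{e\in\partial_US}w_ex_e&\ge\delta|\partial S|-\out(S)&&\text{for every }S\subseteq U,\label{eq:stable}\\
|\partial S|=|\partial_US|+\out(S)&\ge\lambda&&\text{for every }\varnothing\ne S\subsetneq U.\label{eq:conn}
\end{align}

\section{First Algorithm}\label{sec:first}

In this section, we assume that $\vol(U)\le\lambda/\sqrt\eta$. Then $|U|\le\ell^{1/8}$ and
$\out(U)\le\loss(U)\le3K\lambda$. The algorithm for this case does not use the hints.

\begin{theorem}\label{thm:first}
Suppose that $\vol(U)\le\lambda/\sqrt\eta$. Given $H$, $w$, and $U$, we can find in polynomial time
two distinct vertices $u,v$ and the value $x_ux_v$.
\end{theorem}

\begin{definition}
A labeling $z$ of $U$ is \emph{plausible} if
$\sum_{e\in\partial_US}w_ez_e\ge\delta|\partial_US|-\out(S)$ for every $S\subseteq U$.
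\end{definition}

By~\eqref{eq:stable}, the restriction of $x$ to $U$ is plausible. A labeling $z$ is plausible if and
only if $-z$ is. Fix $u_0\in U$. Let $\cT$ be the family of sets $\{u\in U:z_u\ne x_u\}$, taken over
all plausible $z$ with $z_{u_0}=x_{u_0}$.

\begin{lemma}\label{lem:separated}
For every $T\in\cT$, we have $|\partial T|\le D\lambda$. For distinct $T,T'\in\cT$, we have
$\out(T\triangle T')\ge\delta\lambda/2$.
\end{lemma}
\begin{proof}
Suppose that two plausible labelings $z,z'$ differ exactly on $S$. Then $z_e=-z'_e$ for
$e\in\partial_US$. Adding their inequalities for $S$, we get $\delta|\partial_US|\le\out(S)$, and so
$|\partial S|\le2\out(S)/\delta$. For $S=T$, this is at most $6K\lambda/\delta\le D\lambda$. The set
$S=T\triangle T'$ is nonempty and misses $u_0$, so the second claim follows from~\eqref{eq:conn}.
\end{proof}

We now show that $\cT$ has constant size. We need the following classical result.

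\begin{fact}[\citealp{NW,Tut}]
Every $2k$-edge-connected multigraph has $k$ edge-disjoint spanning trees.
\end{fact}

\begin{lemma}\label{lem:count}
$|\cT|\le2^{J+1}$.
\end{lemma}
\begin{proof}
Take $\lambda/2$ edge-disjoint spanning trees of $H[W]$. For each $T\in\cT$, a random one of these
trees has at most $2D$ edges of $\partial T$ in expectation. By Markov's inequality and averaging,
there are a tree and a subfamily $\cT'$, with $|\cT'|\ge|\cT|/2$, such that the tree has at most $4D$
edges of $\partial T$ for every $T\in\cT'$.

Walk around this tree, traversing every edge twice, and order the vertices of $U$ by their first
visit. A \emph{switch} of $T$ is a pair of consecutive vertices in this order, exactly one of which
is in $T$. The walk crosses $\partial T$ between the two vertices of a switch. So every $T\in\cT'$
has at most $8D$ switches.

Let $\tau=\delta\lambda/(40D)$. Divide the order into blocks greedily: start a block with the next
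vertex, and extend it as long as the value of $\out$ on the block stays at most $\tau$. Every block
with more than one vertex has $\out\le\tau$. Every two consecutive blocks together have $\out>\tau$.
Hence, there are at most $6K\lambda/\tau+1\le J$ blocks.

Suppose that $T,T'\in\cT'$ agree on the first vertex of every block. They can differ only in blocks
that contain a switch of $T$ or $T'$. There are at most $16D$ such blocks, and each has more than
one vertex. Therefore, $\out(T\triangle T')\le16D\tau<\delta\lambda/2$. By
Lemma~\ref{lem:separated}, $T=T'$. We conclude that $|\cT'|\le2^J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
By Lemmas~\ref{lem:separated} and~\ref{lem:count}, there are at most $2^{J+1}D\lambda$ edges inside
$U$ on which some plausible labeling is wrong. The number of edges inside $U$ is at least
$$\frac{\vol(U)-\loss(U)}2>\frac{(q-3K)\lambda}2=2^{J+1}D\lambda.$$
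So all plausible labelings agree on some edge $(u,v)$. Since $x$ is plausible, their common value on
any such edge is $x_ux_v$. We find the plausible labelings by exhaustive search, which takes
$4^{|U|}\le N$ tests.
\end{proof}

\section{Second Algorithm}\label{sec:second}

In this section, we assume that $\vol(U)>\lambda/\sqrt\eta$. Then
$\loss(U)\le(2K\sqrt\eta+2\eta)\vol(U)=o(\vol(U))$.

\begin{theorem}\label{thm:second}
Suppose that $\vol(U)>\lambda/\sqrt\eta$. In polynomial time, and without using the hints, we can
choose two distinct vertices $u,v$. Using the hints, we can then compute $x_ux_v$ in polynomial time
with probability at least $1-3N^{-2}$.
\end{theorem}

We first show how to label any small subset of $U$ with a constant number of errors.

\begin{lemma}\label{lem:local}
Let $A\subseteq U$ be a set of at most $\ell^2$ vertices, chosen independently of the hints. With
probability at least $1-3N^{-2}$, we can find in polynomial time a labeling $\hat z$ of $A$ that
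differs from one of $x$ and $-x$ on a set of volume at most $q\lambda$.
\end{lemma}
\begin{proof}
Let $B$ be the union of the sets $B(X,Y)$ over all disjoint seeds $X,Y\subseteq A$. Then
$|B|\le(\ell^2+1)^{2q+2}\ell^5\le1/(2\rho)$. Let $z$ be the labeling from Theorem~\ref{thm:boost},
and let $T=\{u\in V:z_u\ne x_u\}$. The edges on which $z$ is wrong are exactly those in $\partial T$.
If both $A\cap T$ and $A\setminus T$ are large, then they contain seeds $X$ and $Y$, and $\partial T$
contains at least $K\lambda$ edges of $B(X,Y)$. This happens with probability at most $3N^{-2}$. We
let $\hat z$ be the restriction of $z$ to $A$.
\end{proof}

Next, we choose vertices at which stability detects the remaining errors. Let $\gamma=\delta/(8q^2)$.

\begin{definition}
A vertex of $U$ is \emph{light} if its degree is at most $2q\lambda$. Two light vertices are
\emph{tied} if at least $\gamma\lambda$ parallel edges join them. A \emph{clump} is a nonempty set of
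at most $2q$ light vertices that is connected by ties. A vertex $u\in U$ is \emph{good} if
$\out(\{t\})\le\gamma\lambda$ for every vertex $t$ of every clump containing $u$.
\end{definition}

In particular, a vertex that is not light is good. A light vertex is tied to at most $2q/\gamma$
others. So the union of the clumps containing a given vertex has size at most
$\Gamma=(2q/\gamma+1)^{2q}$, which is a constant.

\begin{lemma}\label{lem:good}
There are at least two good vertices. For every clump $S$ that contains a good vertex,
$$\sum_{e\in\partial_US}w_ex_e\ge\frac{3\delta\lambda}4.$$
\end{lemma}
\begin{proof}
At most $\loss(U)/(\gamma\lambda)$ vertices $t$ have $\out(\{t\})>\gamma\lambda$. Every vertex that is
not good is light and shares a clump with one of them. So the vertices that are not good have total
volume at most $(2q\Gamma/\gamma)\loss(U)=o(\vol(U))$. A single vertex has degree at most
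$\vol(U)/2+\loss(U)$. Hence, there are two good vertices.

A clump $S$ has volume at most $4q^2\lambda<\vol(U)$, so $S\ne U$. If it contains a good vertex, then
$\out(S)\le2q\gamma\lambda\le\delta\lambda/4$. The bound follows from~\eqref{eq:stable}
and~\eqref{eq:conn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Choose two good vertices $u$ and $v$. Let $A$ consist of $u$, $v$, all vertices of the clumps that
contain $u$ or $v$, and all neighbors in $U$ of the vertices of these clumps. Then
$|A|\le2+2\Gamma(1+2q\lambda)\le\ell^2$. Compute $\hat z$ as in Lemma~\ref{lem:local}.

A \emph{candidate} is a labeling of $A$ that differs from $\hat z$ on a set of volume at most
$q\lambda$. Such a set has at most $q$ vertices, so we can list all candidates. A candidate $z$
\emph{passes} if $\sum_{e\in\partial_US}w_ez_e>0$ for every clump $S$ containing $u$ or $v$. We find a
candidate that passes and output $z_uz_v$.

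Assume that the conclusion of Lemma~\ref{lem:local} holds. Replacing $x$ with $-x$ if necessary, we
may assume that the restriction of $x$ to $A$ is a candidate. It passes by Lemma~\ref{lem:good}.

Now consider any candidate $z$, and let $T=\{t\in A:z_t\ne x_t\}$. Then $\vol(T)\le2q\lambda$, so $T$
consists of at most $2q$ light vertices. Suppose that $u\in T$. Let $S$ be the connected component of
$u$ in the graph of ties on $T$. It is a clump. No vertex of $S$ is tied to a vertex of
$T\setminus S$, so at most $q^2\gamma\lambda=\delta\lambda/8$ edges join these two sets. On all other
edges of $\partial_US$, we have $z_e=-x_e$. By Lemma~\ref{lem:good},
$$\sum_{e\in\partial_US}w_ez_e\le-\frac{3\delta\lambda}4+2\cdot\frac{\delta\lambda}8<0.$$
Thus $z$ does not pass. The same holds if $v\in T$. Therefore, every candidate that passes has
$z_uz_v=x_ux_v$.
\end{proof}

\section{Recovery Algorithm}\label{sec:recovery}

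We now put the steps together. To \emph{merge} $v$ into $u$ with sign $\sigma$, we multiply the
weights and both hints by $\sigma$ on all edges at $v$, identify $v$ with $u$, and delete the loops.
Every partition of the new graph comes from a partition of the old one, so the new graph is
$c$-thick. If $\sigma=x_ux_v$, then the products $w_ex_e$ and the noise variables of the remaining
edges do not change. In particular, the new weights are $\delta$-stable for the new labeling.

\medskip\hrule\smallskip
\noindent\textbf{Recovery Algorithm}\\
\textbf{Input:} a graph $G$ on $n$ vertices, weights $w$, and two hints.\\
\textbf{Output:} a labeling of $G$.
\begin{enumerate}
\item Let $H=G$. While $H$ has $N>\max(N_0,\ln n)$ vertices, do the following.
\begin{enumerate}
\item If two vertices $u,v$ are joined by at least $N$ edges, let $\sigma$ be the majority value of
the first hint on these edges.
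\item Otherwise, compute $R$ (Theorem~\ref{thm:decoder}) and $U$ (Theorem~\ref{thm:set}). Depending
on $\vol(U)$, use Theorem~\ref{thm:first} or Theorem~\ref{thm:second} to choose $u,v$ and to compute
a value $\sigma$ for $x_ux_v$.
\item Merge $v$ into $u$ with sign $\sigma$.
\end{enumerate}
\item By exhaustive search, find a labeling $z$ of $H$ that maximizes $\sum_ew_ez_e$.
\item Undo the merges and return the resulting labeling of $G$.
\end{enumerate}
If some step cannot be carried out, return an arbitrary labeling.
\smallskip\hrule\medskip

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The algorithm runs in polynomial time. To analyze it, consider an \emph{ideal run}, which uses the
same random bits but always merges with the true sign $x_ux_v$. We stop the ideal run if a set $R$
violates Theorem~\ref{thm:decoder}. In every iteration, the pair $u,v$ and the sets $R$, $U$, $A$,
$B$ are chosen without the hints. Hence, all graphs, pairs, and sets in the ideal run are
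independent of the noise in the hints.

Consider the iteration of the ideal run in which $H$ has $N$ vertices, and condition on these
choices. The two hints are still independent $\theta$-hints for the labeling of $H$. In step~1(a),
the majority is wrong with probability at most $e^{-\theta^2N/2}\le N^{-2}$. In step~1(b), we have
$M\le N^3$. So, given a valid set $R$, the value $\sigma$ is wrong with probability at most
$3N^{-2}$ by Theorems~\ref{thm:first} and~\ref{thm:second}. The set $R$ itself is invalid with
probability at most $N^{-2}$.

The actual run coincides with the ideal run until the first of these failures. By the union bound,
a failure occurs with probability at most $\sum_{N>\ln n}4N^{-2}=O(1/\ln n)$. If there is none, then
the final graph is connected and its weights are stable. Flipping a nonempty proper subset $S$ of
the true labeling decreases $\sum_ew_ez_e$ by at least $2\delta|\partial S|>0$. So step~2 finds the
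true labeling or its negation.
\end{proof}

It remains to reduce Theorem~\ref{thm:main} to Theorem~\ref{thm:stable}. Let $a_1=(a+a')/2$ and
$b_1=(b+b')/2$. We define the weight of an observed bit to be its log-likelihood ratio under the
parameters $a',b'$:
\begin{equation}\label{eq:weights}
w(1)=\frac1Z\ln\frac{a'}{b'}>0,\qquad w(0)=\frac1Z\ln\frac{1-a'}{1-b'}<0,
\end{equation}
where $Z>0$ is chosen so that $\max(w(1),|w(0)|)=1$. We prove the following theorem in
Appendix~\ref{app:lb}.

\begin{theorem}\label{thm:necessary}
There are $c,\delta\in(0,1)$, depending only on $a,b,a',b'$, such that the following holds for every
host graph $G$.
\begin{enumerate}
\item If $G$ is not $c$-thick, then $\opt(G,a',b')\ge1/4$.
\item For $(x,\tilde y)$ drawn from $\SBM(G,a_1,b_1)$, the weights $w_e=w(\tilde y_e)$ are
$\delta$-stable for $x$ with probability at least $1-(2/\delta)\opt(G,a',b')$.
\end{enumerate}
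\end{theorem}

\begin{lemma}\label{lem:split}
For some $\theta\in(0,1)$, depending only on $a,b,a',b'$, we can convert the observations of
$\SBM(G,a,b)$ into observations $\tilde y$ of $\SBM(G,a_1,b_1)$ and two $\theta$-hints, all for the
same $x$ and independent given $x$.
\end{lemma}
\begin{proof}
We treat each edge separately. Let $P_+$ and $P_-$ be the desired laws of the three outputs when
$x_e=1$ and $x_e=-1$. Since $a_1/b_1<a/b$ and $(1-a_1)/(1-b_1)>(1-a)/(1-b)$, for small enough
$\theta$ we have, pointwise,
$$\frac{1-a}{1-b}\le\frac{P_+}{P_-}\le\frac ab.$$
Therefore,
$$Q_1=\frac{(1-b)P_+-(1-a)P_-}{a-b}\qquad\text{and}\qquad Q_0=\frac{aP_--bP_+}{a-b}$$
are probability distributions. We draw the outputs from $Q_{y_e}$. They have the desired law, because
$aQ_1+(1-a)Q_0=P_+$ and $bQ_1+(1-b)Q_0=P_-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We split the observations as in Lemma~\ref{lem:split} and run the Recovery Algorithm with the weights
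$w(\tilde y_e)$. If $G$ is not $c$-thick, then the claim holds with $C=4$ by
Theorem~\ref{thm:necessary}. Otherwise, condition on $x$ and $\tilde y$. The weights are
$\delta$-stable except with probability $(2/\delta)\opt(G,a',b')$, and the two hints remain
independent $\theta$-hints. The result now follows from Theorem~\ref{thm:stable}.
\end{proof}

\appendix

\section{Concentration Inequalities}\label{app:conc}

In this section, we prove Lemma~\ref{lem:repair}. We first bound the effect of a rank-one update on
the potential $\tr A^{-p}$.

\begin{lemma}\label{lem:update}
Let $A\succ0$, let $v\ne0$, and let $p\ge1$ be an integer. Denote $\omega=v^\top A^{-1}v$ and
$\tau=v^\top A^{-p-1}v$. For every $s>-1/\omega$, the matrix $A_s=A+svv^\top$ is positive definite, and
$$\tr A_s^{-p}-\tr A^{-p}\le\frac\tau\omega\bigl((1+s\omega)^{-p}-1\bigr).$$
\end{lemma}
\begin{proof}
Positive definiteness follows from $vv^\top\preceq\omega A$. Let $m_j(s)=v^\top A_s^{-j}v$. By the
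Sherman--Morrison formula, $m_1(s)=\omega/(1+s\omega)$. Differentiating in $s$, we get
$$\bigl(\tr A_s^{-p}\bigr)'=-p\,m_{p+1},\qquad m_{p+1}'=-\sum_{j=1}^{p+1}m_jm_{p+2-j}.$$
The numbers $m_j$ are the moments of a positive measure on $(0,\infty)$. So they form a log-convex
sequence, and $m_jm_{p+2-j}\le m_1m_{p+1}$. Hence, $m_{p+1}(s)(1+s\omega)^{p+1}$ is nondecreasing.
It follows that $m_{p+1}(t)$ is at least $\tau(1+t\omega)^{-p-1}$ for $t\ge0$, and at most this value
for $t\le0$. For either sign of $s$, we obtain
$$\tr A_s^{-p}-\tr A^{-p}\le-p\tau\int_0^s(1+t\omega)^{-p-1}\,dt
=\frac\tau\omega\bigl((1+s\omega)^{-p}-1\bigr).\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Let $A_0=(\beta/4)I$ and $A_j=A_{j-1}+s_jv_jv_j^\top$, where $s_j=\xi_j^F-\beta/2$. We decide whether
$j\in F$ before we look at $\xi_j$. Define $\omega$ and $\tau$ as in Lemma~\ref{lem:update} for
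$A_{j-1}$ and $v_j$. We put $j$ in $F$ if $p\omega>\beta/20$. Let $\Phi_j=\tr A_j^{-p}$.

Suppose that $j\notin F$. Then $|s_j|\le3/2$, so $|ps_j\omega|\le1/10$ and $A_j\succ0$. By Taylor's
theorem, $(1+t)^{-p}\le1-pt+2p^2t^2$ whenever $|pt|\le1/10$. Conditioned on the past, $s_j$ has mean
$\beta/2$. Thus,
$$\E(1+s_j\omega)^{-p}\le1-\frac{p\omega\beta}2+\frac92p^2\omega^2\le1.$$
By Lemma~\ref{lem:update}, the potential does not increase in expectation.

Suppose that $j\in F$. Then $s_j\ge1/2$, so $A_j\succ0$ and $(1+s_j\omega)^p\ge1+\beta/40$. By
Jensen's inequality, $\tau/\omega\ge(\omega/\|v_j\|^2)^p\ge(\beta/(20pr))^p$. By
Lemma~\ref{lem:update},
$$\Phi_{j-1}-\Phi_j\ge\frac\beta{41}\Bigl(\frac\beta{20pr}\Bigr)^p.$$

The potential starts at $\Phi_0=N(4/\beta)^p$ and remains positive. Therefore,
$$\E|F|\le\frac{41}\beta\,N\Bigl(\frac{80pr}{\beta^2}\Bigr)^p\le\frac{41}\beta\,2^{-p}N.$$
Finally, $A_m\succ0$ implies the required matrix inequality.
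\end{proof}

\section{Lower Bounds}\label{app:lb}

In this section, we prove Theorem~\ref{thm:necessary}. We use the weights~\eqref{eq:weights}
throughout. An edge \emph{agrees} with $x$ if $w_ex_e>0$, and \emph{disagrees} otherwise. We say that
an instance is \emph{ambiguous} if $\sum_{e\in\partial S}w_ex_e\le0$ for some nonempty $S\subsetneq V$.

\begin{lemma}\label{lem:ambiguous}
An instance of $\SBM(G,a',b')$ is ambiguous with probability at most $2\opt(G,a',b')$.
\end{lemma}
\begin{proof}
Flipping the labels in $S$ decreases the log-likelihood by $Z\sum_{e\in\partial S}w_ex_e$. So the
instance is ambiguous exactly when $\pm x$ is not the unique most likely pair of opposite labelings.
Condition on the observations, and let $\pi$ be the largest posterior probability of such a pair.
Every estimator fails with probability at least $1-\pi$. If the most likely pair is unique, then the
instance is ambiguous with probability $1-\pi$. Otherwise, $\pi\le1/2$. In both cases, the probability
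is at most $2(1-\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
1. In $\SBM(G,a',b')$, given $x$, the edges disagree independently, each with probability at least
$\beta=\min(1-a',b')$. Let $c_0=1/(8\ln(1/\beta))$. Consider a partition into $j\ge2$ parts that cuts
fewer than $c_0j\ln j$ edges. At least $j/2$ parts have at most $4c_0\ln j$ outgoing edges. Among
them, we greedily choose $j/(8c_0\ln j+2)$ or more parts with no edges between them. For each chosen
part, all outgoing edges disagree with probability at least $\beta^{4c_0\ln j}=j^{-1/2}$. These events
are independent, and each makes the instance ambiguous. So there is a constant $j_0\ge2$ such that,
if $j\ge j_0$, the instance is ambiguous with probability at least $1/2$.

Let $c=\min(c_0,1/(j_0\ln j_0))$. If $G$ is not $c$-thick, then either it has a partition as above
with $j\ge j_0$, or it is disconnected. In the latter case, every instance is ambiguous. By
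Lemma~\ref{lem:ambiguous}, $\opt(G,a',b')\ge1/4$.

2. We turn an instance of $\SBM(G,a_1,b_1)$ into an instance of $\SBM(G,a',b')$ by adding noise. We
flip the bit of every agreeing edge independently, with probability $1-a'/a_1$ if $x_e=1$, and with
probability $1-(1-b')/(1-b_1)$ if $x_e=-1$. Let $s>0$ be the smaller of these two probabilities, let
$\omega=\min(w(1),|w(0)|)$, and let $\delta=s\omega/4$.

Suppose that the original weights are not $\delta$-stable. Then there is a set $S$ with
$k=|\partial S|\ge1$ and $\Sigma=\sum_{e\in\partial S}w_ex_e<\delta k$. Let $\Sigma'$ be the same sum
after we add the noise. Each flip decreases the sum by at least $1$. If $\Sigma\le0$, then
$\Sigma'\le0$. If $\Sigma>0$, then at least $\omega k/2$ edges of $\partial S$ agree, and so
$$\E\Sigma'\le\delta k-s\omega k/2=-\delta k.$$
Since $\Sigma'\ge-k$, we have $\Sigma'\le0$ with probability at least $\delta$.

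Thus, whenever the original weights are not $\delta$-stable, the new instance is ambiguous with
conditional probability at least $\delta$. By Lemma~\ref{lem:ambiguous}, the original weights fail to
be $\delta$-stable with probability at most $(2/\delta)\opt(G,a',b')$.
\end{proof}

\end{document}
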